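\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\A{\mathbb{A}}\def\P{\mathbb{P}}
\def\O{\mathcal{O}}\def\cH{\mathcal{H}}\def\cZ{\mathcal{Z}}\def\cY{\mathcal{Y}}
\def\cC{\mathcal{C}}\def\cG{\mathcal{G}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\cE{\mathcal{E}}\def\g{\mathfrak{g}}\def\h{\mathfrak{h}}\def\m{\mathfrak{m}}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}

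\begin{document}
\title{Class groups of cubic extensions with a given resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the average size of $\Cl_{F/K}[2]$ as $F$ runs, in order of discriminant, through the cubic extensions of any number field $K$ with any fixed quadratic resolvent. It is $1+2^{1-u}$ for the Hecke unramified extensions and $1+2^{-u}$ for the others, where $u$ is the relative unit rank. This proves the first moment of the Shnidman--Siad heuristics for every cubic family. For Kummer extensions $K(\sqrt[3]{n})$ we also treat the ordering by $n$, with no condition on $K$ or on the number of Hecke primes. The proof relates Selmer elements to rational points on the adjoint variety of $G_2$, which we count using the equidistribution of $\SO(3)$-periods.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bhargava \cite{Bh} proved that $|\Cl_F[2]|$ has average $5/4$ over totally real cubic fields and $3/2$ over complex ones. The fields with a given quadratic resolvent form a thin subfamily \cite{CM}, in which the average can be different. Shnidman and Siad \cite{SS} showed that for the fields $\Q(\sqrt[3]{n})$, ordered by $n$, it is $2$ in the wild case $n\not\equiv\pm1\pmod 9$ and $3/2$ in the tame case. They proved similar results over several imaginary quadratic fields of class number one, explained the dichotomy by a reciprocity law, and predicted the answer for other resolvents and base fields.

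We prove that their prediction for the average is correct in all cubic cases. Over $\Q$ the result reads as follows.

\begin{theorem}\label{thm:Q}
Let $D$ be a squarefree integer, and order by absolute discriminant the cubic fields $F$ with discriminant in $D\,\Q^{\times2}$. If $D=\pm3$, treat separately the fields that are wildly and tamely ramified at $3$. The average of $|\Cl_F[2]|$ is
\begin{enumerate}
\item $2$ for $D=-1$ and for the wild fields with $D=-3$, and $3/2$ in all other cases with $D<0$;
\item $3/2$ for $D=1$ and for the wild fields with $D=3$, and $5/4$ in all other cases with $D>0$.
\end{enumerate}
\end{theorem}

Now let $K$ be a number field and $D\in K^\times$. Let $r$ be the number of real places at which $D>0$. A cubic extension $F/K$ with discriminant in $DK^{\times2}$ has relative unit rank $u=[K:\Q]+r$. Following \cite{SS}, call $F/K$ \emph{Hecke ramified} if $\mathrm{Disc}_{F/K}\mathrm{Diff}_{F/K}^{-1}$ is not the square of an ideal. By \cite[Lemma 3.3]{SS}, this means that for some finite place $v$,
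\begin{equation}\label{eq:hecke}
v(D)\text{ is odd and }F\otimes K_v\simeq K_v\times K_v(\sqrt D).
\end{equation}
Write $\Cl_{F/K}$ for the cokernel of $\Cl_K\to\Cl_F$, and $\Cl^+_{F/K}$ for its narrow analogue.

\begin{theorem}\label{thm:main}
Let $\mathcal F$ be the family of cubic extensions of $K$ with discriminant in $DK^{\times2}$ and with prescribed completions at a finite, possibly empty, set of places. Let $\mathcal F^1$ and $\mathcal F^2$ be its Hecke unramified and Hecke ramified parts, ordered by the norm of the discriminant. Whenever they are non-empty, the averages over them are
\[
\begin{array}{c|cc}
 & |\Cl_{F/K}[2]| & |\Cl^+_{F/K}[2]|\\ \hline
\mathcal F^1 & 1+2^{1-u} & 1+2^{-u}(4^r+(-2)^r)\\
\mathcal F^2 & 1+2^{-u} & 1+2^{-u}4^r
\end{array}
\]
\end{theorem}

For non-square $D$, the first column is the $\Z/2\Z$-moment predicted in \cite[\S1.4]{SS}. For square $D$ it is the $\mathbb F_4$-moment predicted by Sawin and Wood \cite{SW}.

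The ordering by $n$ favours a set of Kummer extensions that has density zero in the discriminant ordering, so it needs its own statement. For $n\in K^\times/K^{\times3}$ write $(n)=\mathfrak a_1\mathfrak a_2^2\mathfrak c^3$, with $\mathfrak a_1,\mathfrak a_2$ coprime squarefree integral ideals.

\begin{theorem}\label{thm:kummer}
For $D=-3$, Theorem \ref{thm:main} also holds when the extensions $K(\sqrt[3]{n})$ are ordered by $\Nm(\mathfrak a_1\mathfrak a_2^2)$.
\end{theorem}

The cases $K=\Q(\sqrt{-3})$ and $K=\Q$ contain \cite[Theorems 1.1 and 1.2]{SS}. We obtain no error terms, and we do not address the higher moments or higher degrees covered by the heuristics.

\subsection{Methods}
The fields in $\mathcal F$ are indexed by elements $a$ of $E=K[\sqrt{-3D}]$. We identify their $2$-Selmer elements with $\SO(V)$-orbits of certain Lagrangian subspaces $L\subset V\otimes E$, where $V$ is a ternary quadratic space. If $E$ is split and one component of $a$ is fixed, these Lagrangians form a quadric, and the circle method applies as in \cite{SS,ABS}. In the discriminant ordering there is no such quadric.

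We therefore count pairs $\Pi\subset L$ with $\Pi$ a plane. Such a pair has an invariant $\alpha\in E$, and the pairs with given $\alpha$ form an open subset of a homogeneous space for $G_2$. Their number is a sum of $\SO(V)$-periods of a single function on $G_2(K)\backslash G_2(\A)$, and these periods equidistribute as $\alpha$ grows. The theorem of Gorodnik and Oh \cite{GO} gives the sharp lower bound for every $V$. The effective theorem of Einsiedler, Margulis and Venkatesh \cite{EMV} gives the sharp upper bound, but only when $V$ is indefinite at all real places. Poitou--Tate duality and a positivity argument then give equality for all $V$.

\subsection{Previous work}
Bhargava's averages persist under local conditions \cite{BV} and when the shape is confined to a set of positive measure \cite{Ray}. The shapes in our families lie in a null set. Other thin families are treated in \cite{Ru,BHS,SSS}. For the related problem of counting $A_4$-quartic fields, see \cite{BSTTTZ,LoP}.

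Our parameterization is a form of the one by self-adjoint operators in \cite{BG}, and a closely related one appears in \cite{LeP}. The link between Hecke ramification and quadratic refinements is from \cite{SS}. The geometry behind \S\ref{sec:G2} is the description of the lines on a hyperplane section of the Lagrangian Grassmannian \cite[\S6]{Ku}. Counting by equidistribution of periods goes back to \cite{DRS}, and dynamics is applied to class groups in \cite{SSS}. We also use Heath-Brown's determinant method \cite{HB} and Ekedahl's sieve \cite{Ek}.

\subsection{Notation}
\begin{itemize}
\item $E=K[x]/(x^2+3D)$ has conjugation $a\mapsto\bar a$, norm $N$, and trace zero part $E^-$. When $E$ is split we write $a=(a_1,a_2)$.
\item $S$ is a finite set of places, containing the infinite ones, outside which $6$, $D$ and $\disc K$ are units. We take it so large that the rings $\O\subset K$ and $\O_E\subset E$ of $S$-integers have trivial Picard group. Put $K_S=\prod_{v\in S}K_v$ and $E_S=E\otimes K_S$.
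\item $|x|=\prod_{v\in S}|x|_v$. The letter $p$ denotes a prime element of $\O$, so $|p|=\#\O/p$. An integral vector is \emph{primitive} if no $p$ divides it.
\item The \emph{height} of an adelic vector is $\|z\|=\prod_v\|z\|_v$. The \emph{minimum} of an adelic lattice is the least height of a non-zero rational vector. We freely use reduction theory, the divisor bound, and the fact that a box $|x-x_0|_v\le|b|_v$ $(v\in S)$ contains $O(1+|b|)$ elements of $\O$.
\item $[G]=G(K)\backslash G(\A)$. All adelic measures are Tamagawa measures.
\item For $\tau\in E_S^\times$ we always put $X=|N\tau|^3$. Given $0<\theta<1/6$, call $\tau$ \emph{$\theta$-balanced} if $E$ is a field or if $|\tau_1|,|\tau_2|\ge X^\theta$.
\end{itemize}

\section{Selmer groups and their quadratic refinement}

\subsection{The family}\label{sec:family}
Let $k\supset K$ be a field and $a\in E_k^\times$. Extend conjugation to $E_k[\xi]/(\xi^3-\bar a/a)$ by $\bar\xi=\xi^{-1}$. The fixed algebra
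\[F_a=\{x_0+\gamma\xi+\bar\gamma\xi^{-1}:x_0\in k,\ \gamma\in E_k\}\]
is cubic. Its trace form $3x_0^2+6N\gamma$ is independent of $a$ and has discriminant $D$. By Kummer theory for the norm one torus of $E$, the cubic \'etale algebras of discriminant $D$ correspond in this way to the classes in $E_k^\times/k^\times E_k^{\times3}$, up to conjugation.

Call $a\in\O_E\cap E^\times$ \emph{reduced} if $Na$ is squarefree. Every class over $K$ has a reduced representative, unique up to $\O^\times\O_E^{\times3}$. For reduced $a$, the algebra $F_a$ is totally ramified at $p\mid Na$ and unramified at the other $p$. In particular it is a field if $|Na|>1$.

\subsection{The quadratic refinement}
Let $M_a$ be the kernel of the norm $\mathrm{Res}_{F_a/k}\mu_2\to\mu_2$. Then $H^1(k,M_a)$ is the group of square classes $t$ in $F_a$ of square norm, which is isomorphic to $F_a^\times/k^\times F_a^{\times2}$. We write $t=0$ for the trivial class. Let $q(t)\in\mathrm{Br}(k)[2]$ be the difference of the classes of the even Clifford algebras of $\Tr(tx^2)$ and $\Tr(x^2)$. This is the connecting map for the spin cover of $M_a\subset\SO(\Tr x^2)$, which is a quaternion group. Hence $q$ is a quadratic refinement of the cup product \cite{PR}.

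For a finite place $v$, let $\mathcal U_v\subset H^1(K_v,M_a)$ consist of the $t$ with $F_a(\sqrt t)/F_a$ unramified. It has order $|M_a(K_v)|$ by \cite[Lemma 2.6]{SS}.

\begin{lemma}\label{lem:hecke}
If \eqref{eq:hecke} holds at $v$, then $q$ is non-zero on $\mathcal U_v\simeq\Z/2\Z$. Otherwise $q$ vanishes on $\mathcal U_v$.
\end{lemma}
\begin{proof}
If $F_a$ is a field then $\mathcal U_v=0$. If $F_a$ is unramified, so is the spin cover, and $q|_{\mathcal U_v}$ factors through $H^2(\hat\Z,\mu_2)=0$. Otherwise $F_a=K_v\times K_v(\sqrt D)$ is ramified, and $\mathcal U_v$ is generated by $(1,\epsilon)$, with $\epsilon$ the unramified square class of $K_v$. The trace form becomes $\langle1,2\epsilon,2\epsilon D\rangle$, so $q$ takes the value $(\epsilon,-D)_v=(-1)^{v(D)}$.
\end{proof}

\subsection{Equidistribution of Selmer elements}
For reduced $a$, let $\Sel_a\subset H^1(K,M_a)$ be the group of classes unramified outside $S$. Fix $a_0\in E_S^\times$ and a neighbourhood $\mathcal D$ of $a_0$ with a continuous branch of $(a/a_0)^{1/3}$. For $a\in\tau^3\mathcal D$, the resulting cube root of $a/a_0$ identifies $F_a\otimes K_S$ with $F_{a_0}$. This gives a map
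\[\loc\colon\Sel_a\to\cH:=\prod_{v\in S}H^1(K_v,M_{a_0}).\]
The sum of the local refinements is a non-degenerate quadratic form $q\colon\cH\to\Z/2\Z$. The Euler characteristic formula gives $|\cH|^{1/2}=\prod_{v\in S}|M_{a_0}(K_v)|$.

Fix a non-zero $\psi\ge0$ in $C_c^\infty(\mathcal D)$. For $s\in\cH$, let $\nu_\tau(s)$ be the average of $\#\{t\in\Sel_a:\loc t=s\}$ over reduced $a$, with weights $\psi(\tau^{-3}a)$. Theorem \ref{thm:main} will follow from:

\begin{theorem}\label{thm:equi}
Fix $\theta$. As $X\to\infty$ with $\tau$ $\theta$-balanced,
\[\nu_\tau\longrightarrow\nu:=\delta_0+|\cH|^{-1/2}\bigl(1+(-1)^q\bigr).\]
\end{theorem}

At the $r$ real places with $D>0$, the group $H^1(K_v,M_{a_0})$ has order $4$, and $q$ is non-zero on its non-zero elements. At the other infinite places it is trivial. Call $s$ \emph{indefinite} if $s_v\ne0$ at each of these $r$ places. Equivalently, $\Tr(s_vx^2)$ is indefinite at every real place. Let $\hat f$ denote the unitary Fourier transform on $\cH$.

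\begin{lemma}\label{lem:dual}
Suppose $f\ge0$ is supported on $\{q=0\}$ and $\hat f=f$. Then
\[f(0)=|\cH|^{-1/2}\sum_sf(s),\qquad\sum_{s\ \mathrm{indefinite}}f(s)\ge(3/4)^r\sum_sf(s).\]
The hypotheses hold for $s\mapsto\#\{t\in\Sel_a:\loc t=s\}$, for $\nu_\tau$, and for $\nu$.
\end{lemma}
\begin{proof}
The first formula says $f(0)=\hat f(0)$. The Fourier transform of the indicator function of the indefinite elements is supported on the $s$ that vanish at all finite places. There it equals $|\cH|^{1/2}(3/4)^r(-1/3)^{\#\{v:s_v\neq0\}}$, which is positive if $q(s)=0$. Apply Plancherel's formula and keep only the term $s=0$.

Since $H^1(K_p,M_a)=0$ for $p\mid Na$, Poitou--Tate duality shows that $\loc(\Sel_a)$ is its own annihilator. By Lemma \ref{lem:hecke} and reciprocity in the Brauer group, $q$ vanishes on it. This proves the claim for the first two functions. It also shows that $q$ has Arf invariant zero, so $(-1)^q$ is self-dual and $\hat\nu=\nu$.
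\end{proof}

\section{Lagrangians and null planes}

Fix $s\in\cH$ with $q(s)=0$. There is a quaternion algebra $B/K$ that is split outside $S$ and is the even Clifford algebra of $\Tr(s_vx^2)$ at each $v\in S$. Let $V$ be its space of pure quaternions, so that $xy=-\langle x,y\rangle+x\times y$. Put $\det(x,y,z)=\langle x\times y,z\rangle$ and $H=\SO(V)$. A maximal order makes $V$ unimodular over $\O$.

\subsection{Lagrangians}
Extend these operations $E$-linearly to $W=V\otimes E$. On the six-dimensional $K$-space $W$ define the symplectic form $\omega(z,z')=\langle z,\bar z'\rangle-\langle\bar z,z'\rangle\in E^-$. For $\Xi=z_1\wedge z_2\wedge z_3$ put
\[a(\Xi)=\det(z_1,z_2,z_3),\qquad\Omega(\Xi)=\det(\bar z_1,z_2,z_3)+\det(z_1,\bar z_2,z_3)+\det(z_1,z_2,\bar z_3).\]
Let $\cZ$ be the variety of such $\Xi$ for which the span $L$ of the $z_i$ is Lagrangian, $\Omega(\Xi)=0$, and $a(\Xi)$ is invertible. Write $\cZ_a$ for its fibres. The actions of $H$ and $E^\times$ on $W$ induce commuting actions on $\cZ$, and $a(\gamma\cdot\Xi)=\gamma^3a(\Xi)$.

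\begin{lemma}\label{lem:param}
The $H(k)$-orbits on $\cZ_a(k)$ correspond to the $t\in H^1(k,M_a)$ with $\Tr(Dtx^2)\simeq V_k$, and the stabilizers are $M_a$. Under the resulting identification $V_k=F_a$ we have $L=\{z:\bar z=\xi z\}$.
\end{lemma}
\begin{proof}
As $a$ is invertible, $L\otimes E=W$. Let $U$ be the $E$-linear map that agrees with conjugation on $L$. It is self-adjoint because $L$ is Lagrangian. Also $\bar U=U^{-1}$, $\det U=\bar a/a$ and $\mathrm{tr}\,U=\Omega/a=0$, so its characteristic polynomial is $x^3-\bar a/a$. Thus $\xi\mapsto U$ makes $V_k$ a free $F_a$-module of rank one with self-adjoint action. Conversely, such a structure recovers $L$ by descent, and then $\Xi$ from $a(\Xi)=a$. The form on such a module is $\Tr(t'x^2)$ for a well-defined square class $t'$. Its determinant is a square exactly when $t'/D$ has square norm.
\end{proof}

Let $\wp=z_1\wedge z_2\in\wedge^2L$, with plane $\Pi$, and put $\wp^\times=z_1\times z_2$. The linear maps $\Omega(\wp\wedge\cdot)$ and $\omega(z_3,\cdot)$ on $\Pi^\perp$ both vanish on the hyperplane $L$. So there is $A_\Xi(\wp)\in E$ with
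\begin{equation}\label{eq:A}
\Omega(\wp\wedge z)=A_\Xi(\wp)\,\omega(z_3,z)\qquad(z\in\Pi^\perp).
\end{equation}
Taking $z=\gamma\,\overline{\wp^\times}$ and comparing coefficients of $\bar\gamma$ gives $A_\Xi(\wp)=\langle\wp^\times,\wp^\times\rangle/a$. Hence $A_\Xi$ is an $E$-valued ternary quadratic form on $\wedge^2L$, of determinant $a$. Define
\[\cY=\{(\Xi,\wp):\Xi\in\cZ,\ \wp\in\wedge^2L,\ A_\Xi(\wp)\text{ invertible}\}.\]
The action of $\gamma\in E^\times$ on $\cY$ multiplies $A_\Xi(\wp)$ by $\gamma$. We give $\cZ$ and $\cY$ the gauge forms $da\,dh$ and $da\,dh\,d\wp$, where $d\wp$ is the volume form on $\wedge^2L$ determined by $\Xi$.

\subsection{The group $G_2$}\label{sec:G2}
On $\tilde W=W\oplus E^-$, with elements $(z,\eta)$, consider the $K$-valued $3$-form
\[\phi=\Tr\Omega+\sum_{\mathrm{cyc}}\eta_1\,\omega(z_2,z_3).\]
Let $G\supset H$ be the identity component of its stabilizer. Over a field splitting $E$, write $z=(x,y)$, identify $\eta$ with its first component, and put $w=\eta-x-y/2\in B$. With $*$ denoting quaternion conjugation, expanding gives
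\begin{equation}\label{eq:phi}
\phi=-\tfrac34\det(y_1,y_2,y_3)-\sum_{\mathrm{cyc}}\langle y_1,w_2^*w_3\rangle.
\end{equation}
Up to a scalar, this is the $3$-form of a Cayley--Dickson double of $B$. So $G$ is of type $G_2$, has good reduction outside $S$, and preserves $\langle w,w\rangle+\frac34\langle y,y\rangle$; see \cite{SV}.

The norm one group of $B$, acting by $(w,y)\mapsto(gw,y)$, is a subgroup $G'\subset G$. Exchanging the factors of $E$ gives another subgroup $G''$. The groups $G'H$ and $G''H$ are maximal connected subgroups of type $\SO(4)$. They are distinct, since their unique invariant $4$-spaces are $y=0$ and $x=0$. Thus $H$, $G'$ and $G''$ generate $G$. The group $H$ is diagonal in $G'H$, so the Lie algebra $\g$ is a sum of irreducible $H$-modules of dimensions $3,3,3,5$. In particular $\g^H=0$.

A plane $\tilde\Pi\subset\tilde W$ is \emph{null} if $\phi(\tilde\Pi,\tilde\Pi,\cdot)=0$. Null planes are totally isotropic, so they project injectively to $W$. Let $\cC$ be the six-dimensional variety of non-zero bivectors $\pi$ of null planes. It is the orbit of a highest root vector in $\g\subset\wedge^2\tilde W$. The stabilizer $G_\pi$ is an extension of $\SL(\tilde\Pi)$ by a unipotent group, and the invariant gauge form $d\pi$ is homogeneous of degree $3$. We also write $\pi$ for the projection to $\wedge^2W$. Let $\cC^\circ\subset\cC$ be the open set where $\langle\pi^\times,\pi^\times\rangle$ is invertible.

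\begin{proposition}\label{prop:fibration}
There is an $H$-equivariant isomorphism $\cY\simeq E^\times\times\cC^\circ$, $(\Xi,\wp)\mapsto(\alpha,\pi)$, with $\alpha=A_\Xi(\wp)$ and $\wp=\alpha\cdot\pi$. It identifies $da\,dh\,d\wp$ with a $K^\times$-multiple of $(N\alpha)^2d\alpha\,d\pi$.
\end{proposition}
\begin{proof}
By equivariance under $E^\times$ we may take $\alpha=1$. A plane $\Pi\subset W$ lifts to a null plane exactly when $\omega|_\Pi=0$ and $\Tr\Omega(\wp\wedge\cdot)$ vanishes on $\Pi^\perp$, and the lift is then unique. Formula \eqref{eq:A} with $A_\Xi(\wp)=1$ implies these conditions. Conversely, they make $\Omega(\wp\wedge\cdot)$ an $E^-$-valued linear form on $\Pi^\perp/\Pi$. It equals $\omega(z_3,\cdot)$ for a unique $z_3\in\Pi^\perp/\Pi$. Then $\Xi=\wp\wedge z_3$ has $\Omega(\Xi)=0$ and $a(\Xi)=\langle\wp^\times,\wp^\times\rangle$.

Both gauge forms are multiplied by $(N\gamma)^3$ under $\gamma\in E^\times$, so their ratio is a unit on $\cC^\circ$. Over $\overline K$ the ring of functions on $\cC$ is factorial with constant units, because $G$ is simply connected and $G_\pi$ has no characters. The components $a_1,a_2$ of $\langle\pi^\times,\pi^\times\rangle$ are irreducible, since a factor would be an $H$-invariant linear form on $\g$. So the ratio is a constant times $a_1^ia_2^j$, and the symmetry $z\mapsto\bar z$ gives $i=j$. Scaling $\pi$ by $c$ sends $(\Xi,\wp)$ to $(c^2\Xi,c\wp)$ and multiplies both forms by $c^3$. Hence $i=j=0$.
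\end{proof}

Since $\cZ(K_S)\ne\emptyset$, there are null planes at every real place, so $G$ is split over $K$. We have $\vol[H]=2$ and $\vol[G]=\vol[G_\pi]=1$; see \cite{We}. Unfolding therefore gives
\begin{equation}\label{eq:siegel}
\int_{[G]}\sum_{\pi\in\cC(K)}f(g^{-1}\pi)\,dg=\int_{\cC(\A)}f.
\end{equation}

\section{Integral orbits over local fields}

Fix $p$. For $\Xi\in\cZ(K_p)$ put $\ell=\ell(\Xi)=v_p(Na(\Xi))$. The implied constants in this section are absolute.

\begin{lemma}\label{lem:vertices}
Suppose $a(\Xi)$ is integral. The number of $h\in H(K_p)/H(\O_p)$ with $h^{-1}\Xi$ integral is $O(|p|^{\lfloor\ell/3\rfloor})$. If $\ell\le1$, it is $1$ when the class $t$ of $\Xi$ is unramified and $0$ otherwise.
\end{lemma}
\begin{proof}
The cosets $h$ are the self-dual lattices in $V$, that is, the vertices of the tree of $\mathrm{PGL}_2(K_p)$. The Pl\"ucker coordinates of $\Xi$ are $a$ and the entries of $aU$. So we must count the lattices stable under $aU$ and $\bar aU^{-1}$. If $\ell\le1$, these operators generate the maximal order, whose different is a square. A self-dual fractional ideal is unique, and it exists exactly when $t$ has even valuations.

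In general, extend scalars so that $E$ splits and the first component of $U$ is $\xi_1U_0$, with $U_0=\mathrm{diag}(1,\zeta_3,\zeta_3^2)$ in an orthonormal basis. A vertex at distance $v_p(c)$ from the lattice spanned by this basis has a basis $c^{-1}e,e_0,ce'$, where $e,e_0,e'$ is a Witt basis of that lattice. Modulo the maximal ideal, the isotropic vector $e$ is not an eigenvector of $U_0$. By Vandermonde, $\langle U_0e,e\rangle$ and $\langle U_0^{-1}e,e\rangle$ are not both zero there. So on the new lattice $U_0$ and $U_0^{-1}$ both have norm at least $|c|_p^{-1}$, and one has norm at least $|c|_p^{-2}$. Integrality of $a_1\xi_1U_0$ and $a_2\xi_1^{-1}U_0^{-1}$ now forces $3v_p(c)\le\ell$. The vertices being counted thus form a set of diameter at most $2\ell/3$, which gives the bound.
\end{proof}

If $\Xi$ is primitive, then $A_\Xi$ is integral by \eqref{eq:A}, since $\Pi^\perp/\Pi$ is unimodular. Let $Z_i(\Xi)$ be its number of zeros in $\P^2(\O/p^i)$, with $Z_0=1$.

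\begin{lemma}\label{lem:zeros}
We have $Z_i\ll|p|^{\min(2i,\,3i/2+\ell/12)}$. If $\ell=0$ then $Z_i\le4$. If $\ell=1$ then $Z_1\le4$ and $Z_i\le2|p|^i$. In these two cases the quartic form $NA_\Xi$ is non-zero modulo $p$.
\end{lemma}
\begin{proof}
If $p^c$ is the content of $A_\Xi$, then $6c\le\ell$. Completing the square shows that a primitive ternary form is divisible by $p^{i-c}$ on a set of measure $O(|p|^{-(i-c)/2})$. This gives the first bound. After splitting $E$, the form $A_\Xi$ is a pair of conics with determinants $a_1,a_2$. For $\ell=0$ they are $\langle x,x\rangle=0$ and $\langle U_0^{-1}x,U_0^{-1}x\rangle=0$, which meet transversally modulo $p$. For $\ell=1$ they reduce to a smooth conic and a pair of lines.
\end{proof}

We next compare the integral structures on $\cY$ and $\cC$. Let $\cM\subset\tilde W_{K_p}$ be the standard lattice, let $\alpha\in\O_E\otimes\O_p$ be primitive with $N\alpha\ne0$, and put $e=v_p(N\alpha)$. If $e=0$, put $\cG_p(\alpha)=\{1\}$. Otherwise $E$ splits at $p$, and we order its factors so that $v_p(\alpha_1)=e$. Let $\cG_p(\alpha)$ represent the cosets $g\SL_2(\O_p)$ in $G'(K_p)=\SL_2(K_p)$ for which $p^eg$ is a primitive matrix. There are $|p|^{2e}(1+|p|^{-1})$ of them. Define a function on $\cY(K_p)$ by
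\[\Theta_p(\alpha,\pi)=\#\{g\in\cG_p(\alpha):g^{-1}\pi\in\cC(\O_p)\}\]
for primitive $\alpha$, and $\Theta_p=0$ otherwise. Here $\cC(\O_p)$ is the set of primitive points.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item If $\Theta_p(\Xi,\wp)>0$, then $\wp=p^j\wp_0$ and $\Xi=p^{i+2j}\Xi_0$, where $\wp_0,\Xi_0$ are primitive, $i,j\ge0$, and $p^i\mid A_{\Xi_0}(\wp_0)$. Moreover $\Theta_p\le m_j(\Xi_0)$, where $m_0=1$ and, for $j\ge1$, $m_j=2|p|^j$ if $\ell(\Xi_0)\le1$ and $m_j=2|p|^{2j}$ otherwise.
\item If $\Xi$ and $\wp$ are integral, $\ell(\Xi)\le1$ and $A_\Xi(\wp)$ is primitive, then $\Theta_p(\Xi,\wp)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\cM^+=\cM$ if $e=0$. For $e>0$ put $\cM^+=\{(w,y):p^ew\text{ and }y\text{ are integral}\}$. It contains $g\cM$ for all $g\in\cG_p(\alpha)$. An isotropic vector $(z,\eta)$ lies in $\cM^+$ exactly when $\alpha z$ is integral. Thus $\tilde\Pi_0=\tilde\Pi\cap\cM^+$ maps isomorphically onto the integral vectors of $\Pi$.

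If $g$ is counted by $\Theta_p$, it follows that $\wp=p^j\wp_0$, where $|p|^j$ is the index of $\tilde\Pi\cap g\cM$ in $\tilde\Pi_0$. Write $\Omega(\wp_0\wedge\cdot)=\alpha\,\omega(z_3,\cdot)$ on the unimodular lattice $\Pi^\perp/\Pi$. As $\alpha$ is primitive, $z_3$ is integral, say of content $p^i$. This gives the first assertion of (1). The other assertions are clear if $e=0$, so let $e>0$.

Suppose first that $p^ew$ has a primitive column $c$ for some $(w,y)\in\tilde\Pi_0$. The lattices $p^eg\O_p^2$ correspond to the points of $\P^1(\O/p^{2e})$. Those being counted contain $p^jc$. There are at most $2|p|^j$ such lattices, and exactly one if $j=0$. For any two vectors of $\tilde\Pi_0$, isotropy and \eqref{eq:phi} give
\[w_1^*w_2=-\tfrac34\bigl(\langle y_1,y_2\rangle+y_1\times y_2\bigr),\]
which is integral. Since $w_1^*$ is the adjugate of $w_1$, any two columns of such matrices $w$ have integral determinant. So all these columns lie in $g\O_p^2$, where $g$ is the coset determined by $c$. Hence $\tilde\Pi_0\subset g\cM$, and $\Theta_p=1$ if $\wp$ is primitive.

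Otherwise $\alpha_1x\equiv0\pmod p$ on $\tilde\Pi_0$. Then $\ell(\Xi_0)\ge2$, so this case does not occur in (2). The coordinate $y$ embeds $\tilde\Pi_0/p$ in $V/p$, so some vector has $\langle y,y\rangle$ a unit. Its $w$ has unit determinant, and $p^jg^{-1}w$ is integral. So $g$ is within distance $2j$ of $w$ in the tree, which leaves at most $m_j$ choices.
\end{proof}

For $\Xi=p^c\Xi_0$ with $\Xi_0$ primitive, put $\Lambda_p(\Xi)=\sum|p|^jm_j(\Xi_0)Z_i(\Xi_0)$, summed over $i,j\ge0$ with $i+2j=c$.

\begin{corollary}\label{cor:tailweight}
If $\ell\ge2$, then $\sum_{h\in H(K_p)/H(\O_p)}\Lambda_p(h^{-1}\Xi)\ll\ell^2|p|^{\ell-\max(2,\,\ell/4)}$.
\end{corollary}
\begin{proof}
Fix $i,j$ and put $\ell_0=\ell-2i-4j$. By Lemmas \ref{lem:vertices} and \ref{lem:zeros}, the corresponding terms sum to $O(|p|^{\ell-d})$, where $d=2i+2j$ if $\ell_0=0$ and $d=1+i+2j$ if $\ell_0=1$. For $\ell_0\ge2$ we may take $d=\lceil2\ell_0/3\rceil+\max(0,i/2-\ell_0/12)+j$. In each case $d\ge\max(2,\ell/4)$.
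\end{proof}

\section{Equidistribution of periods}

Because $\g^H=0$, only finitely many proper $K$-subalgebras $\m\subset\g$ contain $\h=\mathrm{Lie}(H)$, and they are semisimple \cite[\S1.2]{EMV}. Choose a generator $x_\m$ of each $\wedge^{\dim\m}\m$. It is fixed by $H$. For $g\in G(\A)$ with trivial components in $S$, put
\[\cx(g)=\min_\m\prod_p\|g_p^{-1}x_\m\|_p.\]

\begin{proposition}\label{prop:periods}
For $f\in C_c([G])$ we have $\int_{[H]}f(hg)\,dh\to2\int_{[G]}f$ as $\cx(g)\to\infty$. Suppose that $s$ is indefinite, and that $f$ is smooth and invariant under a fixed compact open subgroup of $G(\A_f)$. Then the error is $O(\cx(g)^{-\delta}\mathcal S(f))$, where $\delta>0$ and $\mathcal S$ is a Sobolev norm weighted by a power of the height in the cusp.
\end{proposition}
\begin{proof}
The measure on $[H]$ is twice an average of the probability measures on translates $[\tilde H]h_0$, where $\tilde H$ is the simply connected cover and $h_0\in H(\A)$. It suffices to treat these uniformly.

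Consider a sequence of translates $[\tilde H]g_i$. Since $H$ has finite centralizer, \cite[Theorem 1.7]{GO} says the following. No mass escapes. For a convergent subsequence whose limit is not Haar measure, there are a proper connected $K$-subgroup $M$ and elements $\delta_i\in G(K)$, $h_i\in H(\A)$ such that $\delta_iH\delta_i^{-1}\subset M$ and $\delta_ih_ig_i$ converges. In that case put $\m_i=\mathrm{Lie}(\delta_i^{-1}M\delta_i)$. Invariance of the Killing form shows that $\delta_ix_{\m_i}$ takes finitely many values. So $g_i^{-1}x_{\m_i}$ is bounded, and hence so is $\cx$. This proves the first claim.

For the second, strong approximation lets us view $f$ on a fixed congruence quotient $\Gamma\backslash G(K_\infty)$. The translate projects to a closed orbit $x_0H(K_\infty)^\circ$ of a group with no compact factor and finite centralizer. By \cite[Theorem 1.3]{EMV}, for every large $Y$ there is an intermediate group $\mathsf M$ such that $x_0\mathsf M$ is closed of volume at most $Y$, and the averages of $f$ over the two orbits differ by at most $Y^{-\delta'}\mathcal S(f)$.

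If $\mathsf M$ is proper, Borel density shows that it comes from a $\Q$-subalgebra $\m\subsetneq\g(K)$ containing $\h(K)$. This is a $K$-subspace, because $\m=[\h(K),\m]$. The discriminant of $x_0\mathsf M$ is the denominator of the Killing-normalized square of its Pl\"ucker vector, so it is $\gg\cx(g)^2$. The volume of such an orbit is $\gg$ a fixed positive power of its discriminant \cite[\S17]{EMV}; see also \cite[Appendix B]{EMMV}. Taking $Y$ to be a small power of $\cx(g)$ therefore forces $\mathsf M=G(K_\infty)$.
\end{proof}

For primitive $\alpha\in\O_E\cap E^\times$ put $\cG(\alpha)=\prod_p\cG_p(\alpha)$.

\begin{lemma}\label{lem:cx}
Suppose $\alpha$ is a unit at all $p$ with $|p|$ below a suitable constant, and let $g\in\cG(\alpha)$. Then $\cx(g)\gg|N\alpha|$ if $E$ is a field, and $\cx(g)\gg\min(|\alpha_1|,|\alpha_2|)$ if $E$ is split.
\end{lemma}
\begin{proof}
Each $\m$ is its own normalizer, so $x_\m$ is not fixed by both $G'$ and $G''$. If $E$ is a field, these groups are Galois conjugate and neither fixes it. Say $G'$ does not fix $x_\m$. The group $H$ fixes $x_\m$ and induces all inner automorphisms of $G'$. So if $x_\m$ had no component of negative weight for one non-trivial cocharacter of $G'$, the same would hold for all of them. Then every torus of $G'$ would fix $x_\m$, a contradiction. A non-zero component of negative weight is primitive at almost all primes. Up to $H(\O_p)$ on the left and $G(\O_p)$ on the right, $g_p^{-1}$ is the value at $p^e$ of the standard cocharacter. Hence $\|g_p^{-1}x_\m\|_p\ge|p|^e$ at the primes where $g_p\in G'$. At almost all other primes this norm is at least $1$, since the Killing norm of $x_\m$ is a unit.
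\end{proof}

\section{The counting problem and the cusp}\label{sec:cusp}

Choose $\Psi_S\ge0$ in $C_c^\infty(\cZ(K_S))$, supported on points of class $s$, whose $H(K_S)$-orbital integral at such a point is $\psi(a)$. Let $\Psi_p$ be the indicator function of the integral points with $\ell\le1$. Put $\Psi=\Psi_S\prod_p\Psi_p$ and $I=\int_{\cZ(\A)}\Psi$. Let $\tau$ act at the places in $S$. The \emph{mass} of a set of pairs $(h,\Xi)$ is its contribution to
\[\int_{[H]}\sum_{\Xi\in\cZ(K)}\Psi(h^{-1}\tau^{-1}\Xi)\,dh.\]
Let $\cN(\tau)$ be the mass of the pairs with $t\ne0$.

Assume $X$ is large, so that each $F_a$ is a field. Unfold, using Hasse--Minkowski and Lemmas \ref{lem:param} and \ref{lem:vertices}. The only orbits with positive mass are the $(a,t)$ with $a$ reduced, $t\in\Sel_a$ and $\loc t=s$. Each has mass $c_H\psi(\tau^{-3}a)$, where $c_H=\prod_p\vol H(\O_p)$. Since $|\mathcal U_p|=|M_a(K_p)|$, we also have $I=c_H|\cH|^{-1/2}c_{\rm red}\int\psi$, where $c_{\rm red}$ is the density of reduced elements. For balanced $\tau$, the squarefree sieve gives $\sum_a\psi(\tau^{-3}a)\sim Xc_{\rm red}\int\psi$. Therefore
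\begin{equation}\label{eq:goal}
\nu_\tau(s)=\delta_0(s)+(1+o(1))\,|\cH|^{-1/2}\,\frac{\cN(\tau)}{IX},
\end{equation}
and our goal is $\cN(\tau)\sim2IX$.

\subsection{Lagrangians with a short vector}
The height $\|h^{-1}\tau^{-1}z\|$ makes $L$ a lattice of covolume $\asymp1$. Let $\mu=\mu(h,\Xi)$ be its minimum.

\begin{proposition}\label{prop:cusp}
Pairs with $t=0$ have $\mu\ll X^{-1/6}$. For $\epsilon\le1$, the pairs with $t\ne0$ and $\mu\le\epsilon$ have mass $\ll X^{1+o(1)}\epsilon^{1/2}$.
\end{proposition}
\begin{proof}
If $t=0$, the self-dual lattice is $\mathrm{Diff}^{-1/2}$. So $\gamma+\bar\gamma\xi^{-1}$ is an integral vector of $L$ for every $\gamma\in\O_E$. Its height is $\ll\prod_{v\in S}\|\gamma/\tau\|_v$, and Minkowski's theorem gives the first claim.

Now let $t\ne0$, and let $z\in L$ be primitive of height at most $\epsilon$. Put $b=(\rho,\beta)=(\langle z,\bar z\rangle,\langle z,z\rangle)\in\O\times\O_E$. Let $b'=(\rho/N\tau,\beta/\tau^2)$ at the places in $S$, and $b'=b$ elsewhere. Then
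\[\|b\|_\tau:=X^{1/3}\prod_{v\in S}\|b'\|_v\ll Q:=X^{1/3}\epsilon^2.\]
By Lemma \ref{lem:param} we have $z\in a\xi F_a$. So the element
\[y=3Dtz\bar z=\rho+\beta\xi+\bar\beta\xi^{-1}\]
represents $t$ in $F_a^\times/K^\times F_a^{\times2}$. It therefore suffices to count pairs $(a,b)$, with $b$ taken up to scalars. Taking the norm of $y$ gives
\begin{equation}\label{eq:conic}
R_b(a):=(\rho^3-3\rho N\beta)Na+\Tr(\beta^3\bar a^2)=3Dx_3^2\quad\text{for some }x_3\in K.
\end{equation}
Up to a unit, the binary form $R_b$ has discriminant $(\rho^2-N\beta)^2(\rho^2-4N\beta)$.

\emph{The case $\rho^2=4N\beta$.} If $\rho=0$ then $y^3\in K$. Otherwise $y=\frac\rho2(x+2)$, where $x=\zeta+\zeta^{-1}$ and $\zeta=2\beta\xi/\rho$, and $(x+2)(x-1)^2=\zeta^3+\zeta^{-3}+2\in K$. Either way $t=0$, so this case does not occur.

\emph{The case $\rho^2=N\beta\neq0$.} Write $\beta/\rho=\bar\gamma/\gamma$ with $\gamma\in\O_E$ primitive, and put $Y=X^{1/6}\prod_{v\in S}\|\bar\gamma/\tau\|_v$. Then $1\ll Y\ll Q^{1/2}$, and a dyadic range of $Y$ contains $O(Y^2)$ values of $\gamma$ modulo $\O^\times$. We have $y=\rho(x+1)$ with
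\[(x+1)^2(x-2)=l^2/N(a\gamma^3),\qquad l=a\gamma^3-\bar a\bar\gamma^3.\]
If $p\mid l$ and $p\nmid N\gamma$, then $p\nmid Na$, and the conjugates of $x+1$ have valuations $v_p(l),v_p(l),0$. As $t$ is unramified, $v_p(l)$ is even. Since $l$ lies in a box of volume $O(X^{1/2}Y^3)$, it has $\ll X^{1/4+o(1)}Y^{3/2}$ possible values. Each determines $a$ modulo $\O\bar\gamma^3$, leaving $O(X^{1/2}Y^{-3})$ choices. The total is $\ll X^{3/4+o(1)}Q^{1/4}=X^{5/6+o(1)}\epsilon^{1/2}$.

\emph{The case $\disc R_b\ne0$.} Dividing $b$ by a square, we may assume that its content $m$ is squarefree. We claim that the solutions $(a,x_3)$ of \eqref{eq:conic} lie in $X^{o(1)}$ adelic parallelepipeds centred at $0$, each of volume
\[\mathcal V\ll|m|^3\bigl(X^{1/3}/\|b\|_\tau\bigr)^{9/2}.\]
At a place $v$, rescale by $\tau$ if $v\in S$. The form $R_{b'}$ has norm $\asymp\|b'\|_v^3$. Normalizing and diagonalizing it turns \eqref{eq:conic} into $r_1x_1^2+r_2x_2^2=cx_3^2$, where $|r_2|_v\ll|r_1|_v\asymp1\asymp\|(x_1,x_2)\|_v$. Split the solutions into the range $|x_1|_v^2\ll|r_2|_v$ and the dyadic ranges of larger $|x_1|_v$. In the latter ranges,
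\[|x_3\mp\sqrt{r_1/c}\,x_1|_v\ll|r_2|_v|c|_v^{-1/2}|x_1|_v^{-1}.\]
This gives $O(1+|\log|r_2|_v|)$ parallelepipeds of volume $\ll|r_2|_v|c|_v^{-1/2}$. In the original coordinates this volume is $|\disc R_b|_v\|b'\|_v^{-9/2}$. Outside $S$ the constant in the volume bound is $1$, and one lattice suffices if $p\nmid\disc R_b$.

If $p\mid m$, then $v_p(c)$ is odd, so $r_1x_1^2$ and $cx_3^2$ have different valuations and $x_2$ is a unit. One of these two terms matches $r_2x_2^2$ to leading order, which imposes one of two linear congruences modulo $p$. The other is divisible by $pr_2$. This saves a further $|p|^{3/2}$ in volume. The product formula and the divisor bound now prove the claim.

Choose $p\nmid\disc R_b$ with $C\mathcal V^{1/3}\le|p|\ll X^{o(1)}(1+\mathcal V^{1/3})$, where $C$ is large. Three solutions with the same image in $\P^2(\O/p)$ have determinant divisible by $p^3$. If they lie in one parallelepiped, the product formula makes this determinant zero. No three points of a smooth conic are collinear, and each point gives $O(1)$ values of $a$. So $b$ contributes $\ll X^{o(1)}(1+\mathcal V^{1/3})$ values of $a$.

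Modulo $\O^{\times2}$, the number of $b$ with content $m$ and $\|b\|_\tau\le Y\ll Q$ is $O(X^{1/3}Y^2/|m|^2)$. Indeed, put $Y'=Y/|m|\gg1$. If $E$ is a field, the number is $O(Y'^3)$. If $E$ is split, $b/m$ lies in a box with sides $Y'|\tau_1/\tau_2|$, $Y'$, $Y'|\tau_2/\tau_1|$, and $|\tau_i|\gg1$. Summing over $m$ and dyadic $Y$ gives $X^{o(1)}(X^{1/3}Q^2+X^{5/6}Q^{1/2})\ll X^{1+o(1)}\epsilon$.
\end{proof}

\subsection{Unbalanced Kummer extensions}

\begin{proposition}\label{prop:unbal}
Let $E$ be split. There is $\theta_0>0$ such that $\sum_a\psi(\tau^{-3}a)|\Sel_a|\ll X$ whenever $\tau$ is not $\theta_0$-balanced.
\end{proposition}
\begin{proof}
Say $1\ll|\tau_2|\le X^{\theta_0}$, and put $\sigma=\tau_1/\tau_2$. The kernel of $\loc$ has bounded index, so it suffices to bound $\cN(\tau)$ for $s=0$. Then $V$ is split.

Let $T$ be the second component of $U$. It is self-adjoint with characteristic polynomial $x^3-a_1/a_2$, and $(a_2,T)$ determines $\Xi$. In terms of the suitably scaled coefficients of the binary quartic $e\mapsto\langle Te,e\rangle$ on the conic $\langle e,e\rangle=0$, the equation $\mathrm{tr}\,T^2=0$ reads
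\begin{equation}\label{eq:quadric}
x_1x_5+x_2x_4+x_3^2=0.
\end{equation}
A rational root $e$ of this quartic satisfies $te^2\in KT=KT^4$, which forces $t=0$. So $x_1x_5\ne0$. At $S$, the point $h^{-1}T/\sigma$ is bounded. At $p\nmid a_2$, the point $h^{-1}T$ is integral. At $p\mid a_2$, the point $ph^{-1}T$ is integral and reduces to a nilpotent operator of rank one. Hence $h^{-1}T$ lies in one of $|p|+1$ Kneser neighbours of the standard lattice.

Take $h$ in a Siegel set, with torus parameter $\kappa$. Then $a_2T$ is integral and lies in a box with sides $|a_2\sigma|\kappa^{i-3}$, all of which are $\gg1$ since $x_1\ne0$. The divisor bound gives $|a_2\sigma|^3X^{o(1)}$ solutions. The set $\kappa>X^{7\theta_0}$ has measure $O(X^{-7\theta_0})$, so after summing over $a_2$ it contributes $o(X)$.

For the other $h$, we claim that each of the $\prod_{p\mid a_2}(|p|+1)$ lattices contains $O(|\sigma|^3)$ solutions. This suffices, since these products sum to $O(|\tau_2|^6)$. Reduction theory for $\SO(5)$ reduces the claim to counting solutions of \eqref{eq:quadric} in a box with sides $b_i\in K_S^\times$, where
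\[b_1b_5=b_2b_4=b_3^2,\qquad|b_1|,|b_2|\ll|b_3|\asymp|\sigma|,\qquad|b_i|=|\sigma|X^{O(\theta_0)}.\]
The solutions with $x_1x_2=0$ number at most $|\sigma|^2X^{O(\theta_0)}$. For the rest write $(x_1,x_2)=m(y_1,y_2)$ with $(y_1,y_2)$ primitive, and let $1/Y$ be the height of $(y_1/b_1,y_2/b_2)$. Then $1\ll Y\ll|b_1|$, and a dyadic range of $Y$ contains $O(|b_1b_2|/Y^2)$ points $(y_1:y_2)$. For each of them, $m$ lies in a box of volume $Y$ and divides $x_3^2$. This leaves $O(|b_3|Y^{2/3})$ pairs $(m,x_3)$, and then $O(Y|b_4/b_1|)$ pairs $(x_4,x_5)$. The total is $\ll|\sigma|^3\sum_YY^{-1/3}\ll|\sigma|^3$.
\end{proof}

\section{Counting Lagrangians by their planes}

Throughout this section $\tau$ is $\theta$-balanced, unless we say otherwise.

\subsection{The two ways of counting}
Fix a large $P$. Choose $\chi_S\ge0$ in $C_c^\infty(\cY(K_S))$ with integral $1$ on each fibre over the support of $\Psi_S$. For $|p|\le P$, let $\chi_p$ be the indicator function of the integral $\wp$ with $A_\Xi(\wp)$ a unit, normalized in the same way over the support of $\Psi_p$. By Lemma \ref{lem:zeros}, $\chi_p\le(1-4/|p|)^{-1}$. Let $\chi=\chi_S\prod_{|p|\le P}\chi_p$ and $\Phi_0=\chi\Psi_S\prod_{|p|\le P}\Psi_p$. For a real $\lambda\ge1$, placed at the infinite places, define
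\[\Phi(\Xi,\wp)=\Phi_0(\Xi,\wp/\lambda)\prod_{|p|>P}\Theta_p(\Xi,\wp).\]
Replacing $\wp$ by $\wp/\lambda$ sends $(\alpha,\pi)$ to $(\alpha/\lambda^2,\lambda^3\pi)$. Accordingly, for primitive $\alpha\in\O_E\cap E^\times$ put
\[f_\alpha(\pi)=\Phi_0\bigl(\alpha/\tau\lambda^2,\lambda^3\pi\bigr)\prod_{|p|>P}1_{\cC(\O_p)}(\pi),\qquad\cE_\alpha(g)=\sum_{\pi\in\cC(K)}f_\alpha(g^{-1}\pi).\]
The level of $\cE_\alpha$ is bounded in terms of $P$. By Proposition \ref{prop:fibration} we have, term by term,
\begin{equation}\label{eq:switch}
\int_{[H]}\sum_{(\Xi,\wp)\in\cY(K)}\Phi\bigl(h^{-1}\tau^{-1}(\Xi,\wp)\bigr)\,dh=\sum_\alpha\sum_{g\in\cG(\alpha)}\int_{[H]}\cE_\alpha(hg)\,dh.
\end{equation}
Lemma \ref{lem:cx} gives $\cx(g)\gg X^\theta$ for every $g$ that occurs.

By the product formula, $|\cG(\alpha)|$ is the product of $|N\alpha|_v^2$ over $v\in S\cup\{|p|\le P\}$, times $\prod_{p\mid N\alpha}(1+|p|^{-1})$. The first factor is the Jacobian in Proposition \ref{prop:fibration}. The second factor, the primitivity of $\alpha$, and the volumes of $\cC(\O_p)$ and $\Psi_p$ each contribute Euler factors $1+O(|p|^{-2})$ on average, for $|p|>P$. So \eqref{eq:siegel} and an elementary sieve on $\alpha$ give
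\begin{equation}\label{eq:mainterm}
\sum_\alpha|\cG(\alpha)|\int_{[G]}\cE_\alpha=\bigl(1+O(1/P)+o(1)\bigr)IX|\lambda|^3.
\end{equation}

Consider a term of \eqref{eq:switch} in which $h^{-1}\wp$ has content $n$. For $\tilde z=(z,\eta)\in\tilde\Pi$, the proof of Lemma \ref{lem:theta} shows that
\begin{equation}\label{eq:compare}
\|h^{-1}\tau^{-1}\alpha z\|\ll|\lambda|^2\|(hg)^{-1}\tilde z\|\ll|n|\,\|h^{-1}\tau^{-1}\alpha z\|,
\end{equation}
uniformly in $P$ and $\lambda$.

Finally, $\wedge^2L$ is dual to $L$ under the pairing $\wp\wedge z/\Xi$. Fix a small $c_0>0$, depending only on $\chi_S$. By the product formula, a vector of $L$ of height less than $c_0/|\lambda|$ lies in every plane $\Pi$ that contributes to \eqref{eq:switch}. If instead $(h,\Xi)$ lies in the support of the mass and $\mu|\lambda|\ge c_0$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{h^{-1}\wp\ \mathrm{integral}}\chi\bigl(h^{-1}\tau^{-1}(\Xi,\wp/\lambda)\bigr)=|\lambda|^3\Bigl(1+O_P\Bigl(\frac1{\mu|\lambda|}\Bigr)\Bigr).
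\end{equation}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
If $s$ is indefinite, then $\cN(\tau)\le(2I+o(1))X$. Moreover, there is $\kappa>0$ such that for squarefree $d\in\O$ with $|d|\le X^\kappa$, the pairs with $t\ne0$ and $d\mid Na$ have mass $O(X|d|^{-3/4})$.
\end{proposition}
\begin{proof}
Take $|\lambda|=X^{10\kappa}$. For the second claim we keep $P$ fixed, so we may assume that all prime factors of $d$ have $|p|>P$. By Proposition \ref{prop:cusp}, the pairs with $t\ne0$ and $\mu\le|\lambda|^{-1/4}$ have mass $o(X/|d|)$, and we discard them.

For each remaining pair, restrict \eqref{eq:poisson} to those $\wp$ for which $A_\Xi(\wp)$ is primitive and coprime to $d$. We claim that the restricted sum is at least
\begin{equation}\label{eq:sieve}
\bigl(1-O(1/P)-o(1)\bigr)|\lambda|^3\prod_{p\mid d}(1-4/|p|).
\end{equation}
Poisson summation remains valid in residue classes modulo $dp$ when $|p|\le|\lambda|^{1/10}$. By Lemma \ref{lem:zeros}, each such $p\nmid d$ with $|p|>P$ removes a proportion $O(|p|^{-2})$.

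For larger $p$, use coordinates $y_1,y_2,y_3$ in a reduced basis of $\wedge^2L$. They range over a box with all sides $\gg|\lambda|^{3/4}$. Eliminating $y_3$ from the two components of $A_\Xi$ gives a non-zero form $R(y_1,y_2)$ of bounded degree, whose values have norm $X^{O(1)}$. The points where $y_1y_2R=0$, or where $y_1$ and $y_2$ share a prime with $|p|>|\lambda|^{1/10}$, form a proportion $O(|\lambda|^{-1/10})$. For any other $(y_1,y_2)$, only $O_\kappa(1)$ such primes divide $R$, and each excludes at most four residues of $y_3$. This proves \eqref{eq:sieve}.

By Lemma \ref{lem:theta}(2), all these terms occur in \eqref{eq:switch}. At the corresponding point $hg$, the plane $\tilde\Pi$ has covolume $\asymp|\lambda|^{-3}$, and its minimum is $\gg|\lambda|^{-9/4}$ by \eqref{eq:compare}. Its shortest line completes it to a flag whose stabilizer is a rational Borel subgroup. The Iwasawa decomposition then shows that $hg$ has height $|\lambda|^{O(1)}$ in the cusp. So we may multiply $\cE_\alpha$ by a smooth cutoff, with values in $[0,1]$, that equals $1$ at all such points and leaves a compactly supported function of Sobolev norm $|\lambda|^{O(1)}$.

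Now apply Proposition \ref{prop:periods}. The total error is $X^{1-\delta\theta}|\lambda|^{O(1)}$, which is negligible for small $\kappa$. For $d=1$, comparing \eqref{eq:mainterm} with \eqref{eq:sieve} gives $\cN(\tau)\le(2I+O(1/P)+o(1))X$. Letting $P\to\infty$ proves the first claim.

For $p\mid d$, the point $h^{-1}\pi$ lies in the set $\cC_p^0\subset\cC(\O_p)$ where $p\mid N\langle\pi^\times,\pi^\times\rangle$. This set has measure $O(1/|p|)$. We majorize it without raising the level. Let $e$ be a highest root vector and $\vartheta$ the corresponding coroot, and put $\cC'=p^2\vartheta(p)^{-1}\cC(\O_p)$. This set has volume $|p|^{-6}\vol\cC(\O_p)$. At least half of it consists of points congruent modulo $p$ to a unit multiple of $e$, namely the images of the points with unit $e$-coordinate. As $G(\O_p)$ is transitive on $\cC(\O_p)$,
\[1_{\cC_p^0}\le2|p|^6\int_{\{k\in G(\O_p):\,ke\in\cC^0_p\}}1_{k\cC'}\,dk,\]
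where $dk$ is the Haar probability measure. The right side has integral $2\vol\cC_p^0$.

Use this majorant at every $p\mid d$, and substitute $d^2\pi$ for $\pi$. Then $\cE_\alpha(hg)$ is replaced by a positive combination of values $\cE'_\alpha(hgg_d)$. Here $\cE'_\alpha$ is defined with $d^2\lambda^3$ in place of $\lambda^3$, so its level is unchanged, and $g_d\in\prod_{p\mid d}G(K_p)$ has norm $|d|^{O(1)}$. Heights, Sobolev norms and $\cx$ change by factors $|d|^{O(1)}$, so the error is still negligible. The main term is multiplied by $\prod_{p\mid d}O(1/|p|)$, which proves the second claim.
\end{proof}

Put $\Delta(a)=\sum_{d\mid Na}|d|^{-1/3}$, with $d$ taken modulo units.

\begin{corollary}\label{cor:uniform}
Let $\mathcal K\subset E_S^\times$ be compact, and sum over reduced $a\in\tau^3\mathcal K$. Then $\sum|\Sel_a|\ll X$ for all $\tau$, and $\sum|\Sel_a|\Delta(a)\ll_\theta X$ for $\theta$-balanced $\tau$.
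\end{corollary}
\begin{proof}
Use a partition of unity on $\mathcal K$. By Lemma \ref{lem:dual}, it suffices to count the $t$ with $\loc t$ indefinite. The trivial class contributes $O(X)$. The divisors with $|d|>X^\kappa$ contribute $O(1)$ to $\Delta(a)$, and $\sum_d|d|^{-1/3-3/4}$ converges. So Proposition \ref{prop:upper} gives the second bound. Together with Proposition \ref{prop:unbal}, it gives the first.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
For every $s$ with $q(s)=0$, we have $\cN(\tau)\ge(2I-o(1))X$.
\end{proposition}
\begin{proof}
This time $\lambda$ stays fixed as $X\to\infty$. Call a term $f_\alpha(g^{-1}\pi)$ \emph{stable} if $\|g^{-1}\tilde z\|>|\lambda|^{-2}$ for all non-zero $\tilde z\in\tilde\Pi$. In the unfolding \eqref{eq:siegel}, the plane $\tilde\Pi$ is a Haar-random rank two lattice of covolume $\asymp|\lambda|^{-3}$. So the stable terms carry a proportion $1-O(|\lambda|^{-1})$ of $\int\cE_\alpha$. Their sum is non-negative and lower semicontinuous in $(\alpha/\tau\lambda^2,g)$, and the first of these variables stays in a compact set. By Proposition \ref{prop:periods} and \eqref{eq:mainterm}, the stable terms of \eqref{eq:switch} therefore sum to at least
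\begin{equation}\label{eq:stable}
\bigl(2I-O(1/P)-O(|\lambda|^{-1})-o(1)\bigr)X|\lambda|^3.
\end{equation}

\emph{Terms with $a$ reduced.} By Lemma \ref{lem:theta}, these have $h^{-1}\Xi$ and $h^{-1}\wp$ primitive and $\Theta_p=1$. Stability and \eqref{eq:compare} show that $\Pi$ has minimum $\gg1$. If $c_0$ is small, this forces $\mu|\lambda|\ge c_0$. Then \eqref{eq:poisson} applies, and Proposition \ref{prop:cusp} gives $t\ne0$ for large $X$. Divide by $|\lambda|^3$ and average over $\lambda=2,4,\dots,2^J$. For each pair $(h,\Xi)$ the errors in \eqref{eq:poisson} form a bounded geometric series. So the averaged contribution is at most $(1+O_P(1/J))\cN(\tau)$.

\emph{Terms with $a$ not reduced.} We show that these contribute $O(X|\lambda|^3P^{-1/20}(\log P)^4)$, uniformly in $\lambda$. Fix $(h,\Xi)$, let $c$ be the content of $h^{-1}\Xi$, and let $L_0$ be the lattice of $z\in L$ with $h^{-1}z$ integral. By Lemma \ref{lem:theta}, each term has $\wp=n\wp_0$ and $c=n^2m$, where $\wp_0\in\wedge^2L_0$ is a primitive zero of $A_{\Xi/c}$ modulo $m$. Fix $n$ and the class of $\wp_0$ in $\P^2(\O/m)$. Then $\wp$ lies in the dual of
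\[L_1=n\{z\in L_0:\wp_0\wedge z\in m\O\,\Xi/c\},\]
a lattice of covolume $\asymp|n|$. Suppose $L_1$ has a non-zero vector with $\prod_{v\in S}\|h^{-1}\tau^{-1}z\|_v<c_0/|\lambda|$. This vector lies in $\Pi\cap nL_0$, so the term is unstable by \eqref{eq:compare}. Otherwise Poisson summation gives $O(|n||\lambda|^3)$ choices of $\wp$. Since $\chi\ll(\log P)^4$, the sum of $\chi\prod\Theta_p$ over the stable terms is
\[\ll(\log P)^4|\lambda|^3\prod_{|p|>P}\Lambda_p(h^{-1}\Xi).\]

Now unfold the integral over $[H]$. Let $a^\flat$ be a reduced representative of $a$. By Lemma \ref{lem:vertices}, $t$ is unramified at every $p$ with $p^2\nmid Na$, and each other $p$ allows $O(1)$ local classes. By Corollary \ref{cor:tailweight}, it remains to show that
\begin{equation}\label{eq:tail}
\sum_a\psi(\tau^{-3}a)\,|\Sel_{a^\flat}|\prod_{p^\ell\|Na,\ \ell\ge2}C\ell^2|p|^{\ell-\max(2,\,\ell/4)}\ll XP^{-1/20},
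\end{equation}
where the sum is over $a\in\O_E$ with $Y:=|Na/Na^\flat|>P$.

Fix the class of $a^\flat$. This fixes $Y$ up to a bounded factor. The squarefull part of $Na$ then determines $a$ up to $O(\prod(\ell+1))$ choices. Apply Rankin's trick with exponent $15/16$, using
\[\sum_{\ell\ge2}\ell^3|p|^{\ell/16-\max(2,\,\ell/4)}\ll|p|^{-3/2}.\]
The products in \eqref{eq:tail} belonging to this class sum to
\[\ll Y^{15/16}\prod_{p\nmid Na^\flat}\bigl(1+O(|p|^{-3/2})\bigr)\prod_{p\mid Na^\flat}\bigl(1+O(|p|^{-9/16})\bigr)\ll Y^{15/16}\Delta(a^\flat).\]

For $Y$ in a dyadic range, the $a^\flat$ can be chosen in $O(\log Y)$ sets $\tau'^3\mathcal K$, with $\mathcal K$ fixed and $|N\tau'|^3\asymp X/Y$. In the split case this holds because $Y^{-2}\le|a_i^\flat/a_i|\le Y^2$. If $Y\le X^{\theta/2}$, then $\tau'$ is $\theta/2$-balanced. Otherwise $\Delta(a^\flat)\le X^{o(1)}\le Y^{o(1)}$. In both cases Corollary \ref{cor:uniform} bounds the contribution of the range by $O(XY^{-1/20})$. This proves \eqref{eq:tail}.

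Compare the two contributions with the average of \eqref{eq:stable}. Let $X\to\infty$, then $J\to\infty$, and then $P\to\infty$.
\end{proof}

\section{$2$-torsion in class groups}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
The functions $\nu_\tau$ are bounded, by Corollary \ref{cor:uniform}. Let $\nu'$ be a limit point and put $f=\nu'-\nu$. It is self-dual and supported on $\{q=0\}$. By \eqref{eq:goal} and Proposition \ref{prop:lower}, $f\ge0$. By Proposition \ref{prop:upper}, $f$ vanishes on the indefinite elements. Lemma \ref{lem:dual} gives $f=0$.
\end{proof}

\subsection{Ordering by discriminant}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enlarge $S$ to contain the places with prescribed completion. We may restrict to reduced $a$ in one coset $a_0E_S^{\times3}$, taken modulo $\O_E^{\times3}$. On this coset, $F_a\otimes K_S$ and the Hecke ramification are constant, and the discriminant norm is a constant times $|Na|^2$. Over all cosets, each field is counted the same finite number of times (\S\ref{sec:family}).

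Let $\mathcal U=\prod\mathcal U_v\subset\cH$, the product over the finite places in $S$. By class field theory \cite[\S2]{SS}, $|\Cl_{F_a/K}[2]|=\#\{t\in\Sel_a:\loc t\in\mathcal U\}$. We have $|\mathcal U||\cH|^{-1/2}=\prod_{v\mid\infty}|M_a(K_v)|^{-1}=2^{-u}$. By Lemma \ref{lem:hecke}, the mean of $(-1)^q$ on $\mathcal U$ is $\varepsilon=1$ in the Hecke unramified case and $\varepsilon=0$ otherwise. Hence
\[\sum_{s\in\mathcal U}\nu(s)=1+2^{-u}(1+\varepsilon).\]
For the narrow class group we also allow all classes at the real places. Each of the $r$ relevant places has four classes, on which $(-1)^q$ sums to $-2$. The sum becomes $1+2^{-u}(4^r+\varepsilon(-2)^r)$.

To pass to the discriminant ordering, integrate the numerator and denominator of $\nu_\tau$ over the $\tau\in E_S^\times/\O_E^\times$ with $|N\tau|^3\le Y$. If $E$ is a field, the denominator gives $(c+o(1))Y$. If $E$ is split, it gives $(c+o(1))Y\log Y$. In that case Corollary \ref{cor:uniform} shows that the $\tau$ which are not $\theta$-balanced contribute $O(\theta Y\log Y+Y)$ to both integrals, and we let $\theta\to0$. So the ratio tends to $\nu$. The integrated weight of $a$ is constant for $|Na/Na_0|\le(1-\epsilon)Y$ and zero beyond $(1+\epsilon)Y$, where $\epsilon\to0$ as the support of $\psi$ shrinks to $a_0$. The theorem follows.
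\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
For a rational prime $v\ne3$, a cubic field extension of $\Q_v$ has discriminant $1$ or $-3$ modulo squares. So \eqref{eq:hecke} holds at every $v\ne3$ dividing $D$. If $3\mid D$, it holds at $3$ exactly when $F$ is tame there. Now apply Theorem \ref{thm:main}, with $u=1$ for $D<0$ and $u=2$ for $D>0$.
\end{proof}

\subsection{Ordering Kummer extensions by $n$}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
By Corollary \ref{cor:uniform}, the $n$ with $\Nm\mathfrak a_2>Y$ contribute $O(1/Y)$ to the averages. So we may fix $\mathfrak a_2$, put its primes in $S$, and take $a=(n,1)$ with $n\in\O$ squarefree. As in the proof of Theorem \ref{thm:main}, it suffices to prove Theorem \ref{thm:equi} for these $a$, with weights $\psi(n/\sigma^3)$, where $\sigma\in K_S^\times$ and $X=|\sigma|^3\to\infty$.

The points of $\cZ$ with $a_2=1$ are the operators $T$ of Proposition \ref{prop:unbal}, with $\det T=n$. They lie on the cone $\mathrm{tr}\,T^2=0$ in five variables. The invariant gauge form of this cone is a multiple of $dn\,dh$, as both are $H$-invariant and homogeneous of degree $3$. Define $\Psi$, $I$ and $\cN$ on the cone as in \S\ref{sec:cusp}, so that \eqref{eq:goal} holds.

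Let $\Psi^P$ be obtained from $\Psi$ by requiring only integrality at $|p|>P$. The Hardy--Littlewood asymptotic, with congruence conditions, holds for non-singular quadratic forms in five variables over any number field \cite{Sk,FM}. Thus for each $h$,
\[X^{-1}\sum_T\Psi^P(h^{-1}T/\sigma)\longrightarrow\int\Psi^P=I+O(1/P).\]
For $s=0$, the proof of Proposition \ref{prop:unbal} bounds the terms with $t\ne0$ uniformly in $h$, outside a set whose total contribution is $o(1)$. Dominated convergence gives $\cN\le(2I+o(1))X$.

For any $s$ with $q(s)=0$, remove from $\Psi^P$ the points whose class is trivial at every $|p|\le P$. This removes all terms with $t=0$, and it changes the integral by an amount tending to $0$ as $P\to\infty$. Next write $n=a_1a_2^2k^3$ with $a_1a_2$ squarefree. By Lemma \ref{lem:vertices} and Corollary \ref{cor:uniform}, the terms with $n$ not squarefree have mass $\ll X\sum_{|a_2k|>P}|a_2k|^{-3/2}$, which is $o(X)$ as $P\to\infty$. Fatou's lemma now gives $\cN\ge(2I-o(1))X$.

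So for any limit point $\nu'$, the function $f=\nu'-\nu$ is non-negative and vanishes at $0$. The first formula of Lemma \ref{lem:dual} gives $f=0$.
\end{proof}

\begin{thebibliography}{BSTTTZ}
\bibitem[ABS]{ABS} L. Alp\"oge, M. Bhargava and A. Shnidman, \emph{Integers expressible as the sum of two rational cubes}, arXiv:2210.10730.
\bibitem[Bh]{Bh} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005).
\bibitem[BG]{BG} M. Bhargava and B. Gross, \emph{Arithmetic invariant theory}, Progr. Math. 257 (2014).
\bibitem[BHS]{BHS} M. Bhargava, J. Hanke and A. Shankar, \emph{The mean number of $2$-torsion elements in the class groups of $n$-monogenized cubic fields}, arXiv:2010.15744.
\bibitem[BSTTTZ]{BSTTTZ} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, \emph{Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. 33 (2020).
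\bibitem[BV]{BV} M. Bhargava and I. Varma, \emph{On the mean number of $2$-torsion elements in the class groups, narrow class groups, and ideal groups of cubic orders and fields}, Duke Math. J. 164 (2015).
\bibitem[CM]{CM} H. Cohen and A. Morra, \emph{Counting cubic extensions with given quadratic resolvent}, J. Algebra 325 (2011).
\bibitem[DRS]{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).
\bibitem[EMMV]{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi and A. Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020).
\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).
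\bibitem[FM]{FM} C. Frei and M. Madritsch, \emph{Forms of differing degrees over number fields}, Mathematika 63 (2017).
\bibitem[GO]{GO} A. Gorodnik and H. Oh, \emph{Rational points on homogeneous varieties and equidistribution of adelic periods}, Geom. Funct. Anal. 21 (2011).
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem[Ku]{Ku} A. Kuznetsov, \emph{K\"uchle fivefolds of type c5}, arXiv:1603.03161.
\bibitem[LeP]{LeP} S. Leslie and A. Pollack, \emph{Modular forms of half-integral weight on exceptional groups}, Compos. Math. 160 (2024).
\bibitem[LoP]{LoP} D. Loughran and R. Paterson, \emph{Lower bounds for counting $A_4$-quartic fields}, arXiv:2510.05248.
\bibitem[PR]{PR} B. Poonen and E. Rains, \emph{Self cup products and the theta characteristic torsor}, Math. Res. Lett. 18 (2011).
\bibitem[Ray]{Ray} A. Ray, \emph{On the average $2$-torsion in class groups and narrow class groups of cubic orders with prescribed shape}, arXiv:2601.04503.
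\bibitem[Ru]{Ru} S. Ruth, \emph{A bound on the average rank of $j$-invariant zero elliptic curves}, Ph.D. thesis, Princeton, 2013.
\bibitem[SW]{SW} W. Sawin and M. M. Wood, \emph{Conjectures for distributions of class groups of extensions of number fields containing roots of unity}, arXiv:2301.00791.
\bibitem[SSS]{SSS} A. Shankar, A. Siad and A. Swaminathan, \emph{Counting integral points on symmetric varieties with applications to arithmetic statistics}, arXiv:2304.01050.
\bibitem[SS]{SS} A. Shnidman and A. Siad, \emph{Hecke reciprocity and class groups}, arXiv:2506.13749.
\bibitem[Sk]{Sk} C. Skinner, \emph{Forms over number fields and weak approximation}, Compos. Math. 106 (1997).
\bibitem[SV]{SV} T. A. Springer and F. D. Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, 2000.
\bibitem[We]{We} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.
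\end{thebibliography}
\end{document}
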